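# The PBW theorem for Kac–Moody Yangians and quantum affinizations, and Kac polynomials from vertex operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly when the Yangian and the quantum affinization of a symmetrizable Kac–Moody algebra are flat deformations. This happens if and only if, for all adjacent $i,j$, one of the Cartan entries $a_{ij},a_{ji}$ divides the other. In particular the PBW conjecture of Guay, Regelskis and Wendlandt holds. We compute the root multiplicities of the classical limit in all flat cases. We also show that the Kac polynomials of any quiver without loops are the graded multiplicities of the Lie conformal algebra generated by the Frenkel–Kac vertex operators.

## 1. Introduction

Let $(a_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix with Kac–Moody algebra $\mathfrak g$. Choose positive integers $d_i$ such that $b_{ij}=d_ia_{ij}$ is symmetric. For $i\ne j$ put $p_{ij}=-a_{ij}$, and call $i,j$ *adjacent* if $p_{ij}>0$. Fix a total order on $I$.

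Drinfeld's current relations define the Yangian $Y_\hbar(\mathfrak g)$ and the quantum affinization $U_\hbar(\widehat{\mathfrak g})$. For affine $\mathfrak g$, the latter is the one-parameter quantum toroidal algebra. Modulo $\hbar$, both are enveloping algebras. Gao and Jing [GJ], motivated by Lusztig's theorem that quantization preserves characters, realized the quantum toroidal algebra of type $A$ by vertex operators on an undeformed module. The underlying question is whether the algebras themselves keep their size under quantization, and what that size is.

### Previous results

Write $Y_\hbar(\mathfrak g)/(\hbar)=U(\mathfrak s)$, and filter $Y(\mathfrak g)=Y_\hbar(\mathfrak g)/(\hbar-1)$ by loop degree. Under their standing hypothesis $\min(p_{ij},p_{ji})\le1$, Guay, Regelskis and Wendlandt [GRW, §2.2] state the conjecture that the surjection $U(\mathfrak s)\to\operatorname{gr}Y(\mathfrak g)$ is an isomorphism.

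This was proved in finite type by Levendorskii [Le], in affine type $A$ by Guay [Gu], and in simply laced affine type in [GRW] and by Yang and Zhao [YZ]. For quantum affinizations, see Beck [Be] in finite type and Enriquez [E2], who also identified classical limits in untwisted affine type. To my knowledge, all previously known cases are of finite or affine type.

For general quivers, related algebras are understood. Neguţ [N] presented the quotient by the radical of the Hopf pairing for generic $q$; it has extra relations when some $p_{ij}\ge2$. Jindal–Neguţ [JN] and Muthiah–Weekes [MW] related integral shuffle algebras to Kac polynomials. These results do not address torsion in the algebras given by Drinfeld's relations.

### New results

**Theorem A.** *The following are equivalent.*

1. *For all adjacent $i,j$, one of $a_{ij},a_{ji}$ divides the other.*
2. *$Y_\hbar(\mathfrak g)$ is free over $\mathbb C[\hbar]$.*
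3. *The map $U(\mathfrak s)\to\operatorname{gr}Y(\mathfrak g)$ is an isomorphism.*
4. *$U_\hbar(\widehat{\mathfrak g})$ is topologically free over $\mathbb C[[\hbar]]$.*

Thus the conjecture of [GRW] is true. Flatness also holds for every symmetric matrix and every affine matrix. It fails for $\left(\begin{smallmatrix}2&-3\\-2&2\end{smallmatrix}\right)$.

Let $\mathfrak t$ be the Lie algebra with generators $e_{i,k}$ ($i\in I$, $k\in\mathbb Z$) and relations
$$[e_{i,k+1},e_{j,l}]=[e_{i,k},e_{j,l+1}],\qquad \operatorname{ad}e_{i,k_0}\cdots\operatorname{ad}e_{i,k_{p_{ij}}}(e_{j,l})=0\quad(i\ne j).$$
Define $\mathfrak p$ in the same way using only $k\ge0$. Then $U(\mathfrak t)$ and $U(\mathfrak p)$ are the classical limits of the positive halves of $U_\hbar(\widehat{\mathfrak g})$ and $Y_\hbar(\mathfrak g)$. Give $e_{i,k}$ weight $\alpha_i\in\mathbb N^I$ and *loop degree* $k$.

For partitions, put $\langle\lambda,\mu\rangle=\sum_{a,b}\min(\lambda_a,\mu_b)$. If $\lambda$ has $m_k$ parts equal to $k$, put $(t)_\lambda=\prod_k\prod_{s=1}^{m_k}(1-t^s)$. Let $\operatorname{Exp}$ be the plethystic exponential.

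**Theorem B.** *There are polynomials $M_n(t)\in\mathbb N[t]$, for $0\ne n\in\mathbb N^I$, such that*
$$\sum_k\dim\mathfrak p_{n,k}\,t^k=\frac{M_n(t)}{1-t},\qquad \dim\mathfrak t_{n,k}=M_n(1).$$
*Under the conditions of Theorem A, they are determined by*
$$\operatorname{Exp}\Big(\sum_n\frac{M_n(t)}{t-1}X^n\Big)=\sum_{\lambda=(\lambda^i)_{i\in I}}\frac{t^{\,c(\lambda)}X^{|\lambda|}}{\prod_it^{\langle\lambda^i,\lambda^i\rangle}(t^{-1})_{\lambda^i}},\tag{1}$$
*where the $\lambda^i$ are partitions and*
$$c(\lambda)=\sum_{i<j}\sum_{a,b}\min\big(\lambda^i_a\lambda^j_b,\ p_{ij}\lambda^j_b,\ p_{ji}\lambda^i_a\big).$$

For a symmetric matrix, take a quiver with $p_{ij}$ arrows between $i$ and $j$. Its Kac polynomial $A_n(t)$ counts absolutely indecomposable representations of dimension $n$ over $\mathbb F_t$. Let $V_Q$ be the lattice vertex algebra of the root lattice. Let $\mathcal L\subset V_Q$ be the smallest subspace that contains all $e^{\alpha_i}$ and is closed under the translation operator $\partial$ and the products $a_{(k)}b$, $k\ge0$.

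**Theorem C.** *For every quiver without loops, $\mathcal L_n$ is a free $\mathbb C[\partial]$-module, and*
$$A_n(t)=\sum_w\dim(\mathcal L_n/\partial\mathcal L_n)_w\;t^{1-w},$$
*where $w$ is the conformal weight. If all $p_{ij}\le1$, then $\mathfrak t$ is the Lie algebra of formal modes of $\mathcal L$, and $M_n=A_n$.*

Lie algebras with these multiplicities were known from geometry [BD, SV], but in general they need many generators beyond the Chevalley ones. Here there is one generating field per vertex. The proof of Theorem C uses only Hua's formula from quiver theory. It therefore also gives an elementary proof of the positivity theorem of [HLRV] for these quivers. An analogue for Donaldson–Thomas invariants of symmetric quivers is due to Dotsenko and Mozgovoy [DM].

### Method

We show that flatness is equivalent to a lifting problem for symmetric polynomials with wheel conditions. The duality between Serre relations and wheel conditions goes back to Feigin–Odesskii, Enriquez [E1] and Ding–Jing [DJ]. The filtration by specializations comes from [FS, Ge], and its quantum form is used in [JN]. We prove the versions we need.

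The main new step, in §6, reduces the lifting problem to an inequality for intervals of integers. It needs no explicit generators for the wheel ideal. This matters because the usual generators do not suffice in nonsymmetric type; compare [MW, §1.3].

## 2. The algebras

Put $R=\mathbb C[[\hbar]]$, $K=\mathbb C((\hbar))$ and $q=e^{\hbar/2}$. A bar denotes reduction modulo $\hbar$, and "torsion" means $\hbar$-torsion. We treat two cases together:

- *rational:* $\tau^cz=z+c\hbar/2$ and $v_i=1$;
- *trigonometric:* $\tau^cz=q^cz$ and $v_i=q^{d_i}$.

Write $e_i^\pm(z)=\sum_ke^\pm_{i,k}z^{-k-1}$. The quadratic and Serre relations are
$$(z-\tau^{\pm b_{ij}}w)\,e^\pm_i(z)e^\pm_j(w)=(\tau^{\pm b_{ij}}z-w)\,e^\pm_j(w)e^\pm_i(z),\tag{2}$$
$$\operatorname{Sym}_{z}\sum_{k=0}^m(-1)^k\begin{bmatrix}m\\k\end{bmatrix}_{v_i}e^\pm_i(z_1)\cdots e^\pm_i(z_k)\,e^\pm_j(w)\,e^\pm_i(z_{k+1})\cdots e^\pm_i(z_m)=0.\tag{3}$$
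In (3), $i\ne j$ and $m=p_{ij}+1$.

The Yangian is the $\mathbb C[\hbar]$-algebra generated by $e^\pm_{i,k}$ and commuting elements $h_{i,k}$, for $k\ge0$. Its relations are those coefficients of the rational (2), (3) that involve only nonnegative modes, together with
$$[h_{i,0},e^\pm_{j,l}]=\pm b_{ij}e^\pm_{j,l},\qquad [e^+_{i,k},e^-_{j,l}]=\delta_{ij}h_{i,k+l},$$
$$[h_{i,k+1},e^\pm_{j,l}]-[h_{i,k},e^\pm_{j,l+1}]=\pm\tfrac{\hbar b_{ij}}2\,(h_{i,k}e^\pm_{j,l}+e^\pm_{j,l}h_{i,k}).$$

The quantum affinization is the $\hbar$-adically complete algebra generated by $e^\pm_{i,k},h_{i,k}$ ($k\in\mathbb Z$) and a central element $c$. Its relations are the trigonometric (2), (3) and
$$[h_{i,k},h_{j,l}]=\delta_{k,-l}\tfrac{[kb_{ij}]}k[kc],\qquad [h_{i,k},e^\pm_{j,l}]=\pm\tfrac{[kb_{ij}]}kq^{\mp|k|c/2}e^\pm_{j,k+l},$$
$$[e^+_{i,k},e^-_{j,l}]=\delta_{ij}\frac{q^{(k-l)c/2}\psi^+_{i,k+l}-q^{(l-k)c/2}\psi^-_{i,k+l}}{q-q^{-1}}.$$
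Here $[a]=(q^a-q^{-a})/(q-q^{-1})$, the quotient $[kb]/k$ means $b$ when $k=0$, and
$$\psi_i^\pm(z)=\sum_k\psi^\pm_{i,k}z^{-k}=q^{\pm h_{i,0}}\exp\Big(\pm(q-q^{-1})\sum_{k>0}h_{i,\pm k}z^{\mp k}\Big).$$

The Yangian is nonnegatively graded by loop degree, with $\deg\hbar=1$. Hence $\operatorname{gr}Y(\mathfrak g)=Y_\hbar/(\hbar Y_\hbar+\text{torsion})$. A nonzero torsion element of least degree is not divisible by $\hbar$. So conditions 2 and 3 of Theorem A both say that $Y_\hbar$ is torsion-free. This can be tested after extending scalars to $R$, which we do from now on.

In either case, let $T$ be the uncompleted $R$-algebra generated by $e_{i,k}=e^+_{i,k}$, $k\in\mathbb Z$, with relations (2), (3). Define $P$ in the same way with $k\ge0$. Then $\bar T=U(\mathfrak t)$ and $\bar P=U(\mathfrak p)$. The *vacuum module* is
$$V=T\otimes_PR=T\Big/\sum_{i,\,k\ge0}Te_{i,k}.$$

## 3. Serre relations and wheels

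Fix $n\in\mathbb N^I$ and put $N=\sum n_i$. Take variables $z_x$ indexed by labels $x$, with $n_i$ labels of colour $|x|=i$. Let $\Lambda_n\subset R[z]$ be the ring of polynomials symmetric in each colour.

For an ordering $\pi=(x_1,\dots,x_N)$ of the labels, introduce symbols $[f]_\pi=f\cdot[1]_\pi$, where $f$ is a Laurent polynomial. The symbol $[\prod z_x^{k_x}]_\pi$ represents the word $e_{|x_1|,k_{x_1}}\cdots e_{|x_N|,k_{x_N}}$. The weight-$n$ part of the free algebra is the space of symbols modulo colour-preserving relabelling.

If $|x|,|x'|$ are equal or adjacent, put
$$\omega_{xx'}=z_x-\tau^{b_{|x||x'|}}z_{x'}.$$
Otherwise put $\omega_{xx'}=1=-\omega_{x'x}$ for $|x|<|x'|$. The *quadratic relators* are
$$[\omega_{xx'}]_{(\dots x,x'\dots)}+[\omega_{x'x}]_{(\dots x',x\dots)}.$$
Their multiples give (2), and also (3) for nonadjacent colours. For adjacent colours, (3) consists of the multiples of
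$$\sigma=\sum_{g\in S_m}\sum_k(-1)^k\begin{bmatrix}m\\k\end{bmatrix}_{v_i}[1]_{(g1,\dots,gk,\,*,\,g(k+1),\dots,gm)},\qquad z_*=w.$$
It follows that $P_n$ is a finitely generated $\Lambda_n$-module, and that $T_n=P_n[\zeta^{-1}]$, where $\zeta=\prod z_x$.

Fix a reference ordering of the labels, sorted by colour. Let $\Delta$ be the product of the Vandermonde determinants of the colours. Define
$$\kappa_\pi=\frac{\operatorname{sgn}(\pi)\,\Delta}{\prod_{x\text{ before }x'}\omega_{xx'}},\qquad \operatorname{sh}[f]_\pi=f\kappa_\pi .$$
Let $\iota_\pi$ denote expansion in $\varprojlim_s(R/\hbar^s)((z_{x_1}))\cdots((z_{x_N}))$, that is, in the region $|z_{x_1}|\gg\dots\gg|z_{x_N}|$. Both $\operatorname{sh}$ and the map $[f]_\pi\mapsto\iota_\pi(f\kappa_\pi)$ kill the quadratic relators.

Let $i,j$ be adjacent and put $p=p_{ij}$. A *wheel* is a locus
$$z_{x_s}=\tau^{d_i(2s-p)}z_{x'}\qquad(0\le s\le p),$$
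where the $x_s$ are distinct labels of colour $i$ and $|x'|=j$. Let $W_n\subset\Lambda_n$ be the ideal of polynomials vanishing on all wheels. Let $W_n^0\subset\bar\Lambda_n$ be the ideal of polynomials vanishing on all *classical wheels* $z_{x_0}=\dots=z_{x_p}=z_{x'}$.

**Lemma 1.** *Let $O=K[z]$ in the rational case and $O=K[z^{\pm1}]$ in the trigonometric case. Let $\xi$ be an $O$-combination of symbols with $\operatorname{sh}\xi=0$. Let $J$ be the $O$-span of the quadratic relators.*

*(a) If $n=k\alpha_i$, or $n=k\alpha_i+\alpha_j$ with $k\le p_{ij}$, then $\xi\in J$.*

*(b) If $n=(p_{ij}+1)\alpha_i+\alpha_j$ with $i,j$ adjacent, then $g\xi\in J$ for every $g\in O$ vanishing on the wheels.*

*Proof.* For an ordering $\rho$, put $g_\rho=\prod_{x\text{ before }x'}\omega_{x'x}$. Any ordering can be sorted into $\rho$ by adjacent transpositions, exchanging each pair at most once. Hence $g_\rho\xi\equiv[f]_\rho$ modulo $J$ for some $f$. Applying $\operatorname{sh}$ gives $f=0$. So it suffices to find the ideal generated by the $g_\rho$.

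At a geometric point of $\operatorname{Spec}O$, draw an arrow $x\to x'$ whenever $\omega_{xx'}=0$. All $g_\rho$ vanish exactly when there is an oriented cycle. Since $\tau$ acts freely, the numbers $b_{|x||x'|}$ along a cycle sum to zero. A simple cycle must therefore contain the label of colour $j$ and exactly $p_{ij}+1$ labels of colour $i$.

In case (a) there is no such cycle, so the ideal is $O$.

In case (b), the common zeros are the wheels, which are disjoint smooth curves. At a point of a wheel, the arrows form a single cycle, since a further arrow would give a shorter cycle. Cutting this cycle at an arrow $x\to x'$ gives an ordering $\rho$ for which $g_\rho$ is locally a unit times $\omega_{xx'}$. These linear functions generate the ideal of the wheel. So the $g_\rho$ generate the radical ideal of the union of the wheels. ∎

**Lemma 2** (cf. [J, DJ]). *We have $\operatorname{sh}\sigma=0$. Let $\Theta$ be the image of $\sigma$ under $[1]_\pi\mapsto\iota_\pi\kappa_\pi$. A polynomial annihilates $\Theta$ if and only if it vanishes on the wheels. The same holds modulo $\hbar$, with classical wheels.*

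*Proof.* Write $p=p_{ij}$ and $v=v_i$, and in this proof write $\tau$ for $\tau^{d_i}$. Up to a nonzero factor, $\operatorname{sh}\sigma$ equals
$$\Phi=\operatorname{Sym}_z\sum_k(-1)^k\begin{bmatrix}m\\k\end{bmatrix}_v\prod_{a<b}\frac{z_b-\tau^2z_a}{z_b-z_a}\prod_{a\le k}(\tau^{-p}z_a-w)\prod_{a>k}(z_a-\tau^{-p}w).$$
This is a symmetric polynomial of degree at most one in each $z_a$. It is therefore a $K[w]$-combination of elementary symmetric functions. At $\{z_a\}=\{y,\tau^2y,\dots,\tau^{2p}y\}$ these functions have distinct degrees in $y$, so it suffices to show that $\Phi$ vanishes there.

Only the permutation with $z_a=\tau^{2(m-a)}y$ contributes. It gives a multiple of
$$(\tau^py-w)\sum_k(-1)^k\begin{bmatrix}m\\k\end{bmatrix}_vv^{pk}\prod_{s=1}^p(\tau^{p+2s-2k}y-w).$$
In the rational case, the sum is the $m$-th difference of a polynomial in $k$ of degree at most $m-1$. In the trigonometric case, it is a combination of the sums $\sum_k(-1)^k\left[\begin{smallmatrix}m\\k\end{smallmatrix}\right]_vv^{(p-2s)k}$ with $0\le s\le p$, which vanish by the $q$-binomial theorem. So $\Phi=0$.

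Modulo $\hbar$, we have $\bar\Theta=\pm m!\prod_a\delta(z_a,w)$, where $\delta(z,w)$ is the difference of the two expansions of $(z-w)^{-1}$. This proves the classical assertion and shows $\Theta\ne0$.

By Lemma 1(b), the annihilator of $\Theta$ in $O$ contains the ideal of the wheels. It is a proper ideal, stable under $S_m$. It is also stable under simultaneous translations in the rational case, and under dilations in the trigonometric case. These symmetries act transitively on the union of the wheels, so that union is its zero set. ∎

Call a linear form on $V_n$ *homogeneous of degree $\delta$* if its value on each word of loop degree $k$ lies in $\mathbb C\hbar^{k-\delta}\cap R$ (rational case), or vanishes for $k\neq\delta$ (trigonometric case). For forms on $\bar V_n$ use the second condition.

**Proposition 3.** *Each $r\in W_n$ defines a linear form $V_n\to R$ by*
$$\big\langle r,\ e_{|x_1|}(z_{x_1})\cdots e_{|x_N|}(z_{x_N})\big\rangle=\iota_\pi(r\kappa_\pi).\tag{4}$$
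*Every homogeneous form arises from a unique $r$. The same statements hold for $W_n^0$ and $\bar V_n$.*

*Proof.* For any $r\in\Lambda_n$, formula (4) is compatible with relabelling and with the quadratic relators. It contains no negative powers of the last variable, so it kills words ending in a nonnegative mode.

Consider a Serre relation placed between two words. Call its variables inner and the remaining variables outer. The form kills all its coefficients exactly when $r\kappa^{\rm out}\Theta=0$. Here $\kappa^{\rm out}$ is the expansion of those factors of $\kappa_\pi$ that involve an outer variable. Modulo each power of $\hbar$, its coefficients in the outer variables are Laurent polynomials in the inner ones, so the product is defined.

If $r\in W_n$, the product vanishes by Lemma 2. Conversely, suppose it vanishes. Clearing denominators gives $r\Delta^{\rm out}\Theta=0$, where $\Delta^{\rm out}$ is the corresponding part of $\Delta$. Apply Lemma 2 to each coefficient in the outer variables. Since $\Delta^{\rm out}$ is not identically zero on an inner wheel, $r$ vanishes on it. Thus (4) descends to $V_n$ exactly when $r\in W_n$.

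Next we show that $e_i(z)u$ has only finitely many negative powers of $z$, for every $u\in V/\hbar^sV$. This is true for $u=1$. Suppose it is true for $u$, and write $e_i(z)e_j(w)u=\sum_lG_l(z)w^l$, where $l$ is bounded below. If $e_i,e_j$ commute, there is nothing to prove. Otherwise (2) shows that $(z-a)G_l-a'G_{l-1}$ has finitely many negative powers, for some $a\in\hbar R$ and $a'\in R$. Since $a$ is nilpotent modulo $\hbar^s$, induction on $l$ gives the same for each $G_l$. This proves the claim for every $e_{j,l}u$.

Now take a homogeneous form, and let $G_\pi$ be its value on the product of currents in (4). By the claim, $G_\pi$ lies in the ring defining $\iota_\pi$. By (2), the series
$$\operatorname{sgn}(\pi)\,G_\pi\prod_{x\text{ before }x'}\omega_{xx'}$$
is independent of $\pi$. It has no negative powers, because any variable can be placed last. It is homogeneous, counting $\hbar$ in the rational case, and so it is a polynomial. It is antisymmetric in each colour, so it equals $\Delta r$ with $r\in\Lambda_n$. The factors $\omega_{xx'}$ are invertible in the ring defining $\iota_\pi$, which gives (4).

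The proof modulo $\hbar$ is the same. ∎

## 4. Flatness is a lifting problem

Let $(\mathrm L_n)$ be the statement that the reduction map $W_n\to W_n^0$ is surjective.

**Proposition 4.** *The map $U(\mathfrak p)\to U(\mathfrak t)$ is injective. If $(\mathrm L_n)$ holds, then $P_n$ and $T_n$ are torsion-free. If $P$ or $T$ is torsion-free, then $(\mathrm L_n)$ holds for all $n$.*

*Proof.* Simultaneous translation of the variables acts on the finitely generated $\bar\Lambda_n$-module $\bar P_n$. Its associated primes are therefore translation invariant, so none contains $\zeta$. Hence $\bar P_n\to\bar T_n$ is injective.

By noetherianity, the torsion of $P_n$ and of $T_n$ is killed by a fixed power of $\hbar$. So the torsion vanishes as soon as every torsion element is divisible by $\hbar$. With the injectivity just proved, this shows that $P_n$ is torsion-free if $T_n$ is. The converse holds by localization.

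Assume $(\mathrm L_n)$, and let $\xi\in T_n$ be torsion. Each $\zeta^{-k}\xi$ pairs to zero with $W_n$, so its reduction pairs to zero with $W_n^0$. By Proposition 3, $\zeta^{-k}\bar\xi\in U(\mathfrak t)\mathfrak p$.

Multiplication by $\zeta$ is the automorphism $S:e_{i,l}\mapsto e_{i,l+1}$. Thus $\bar\xi\in U(\mathfrak t)S^k(\mathfrak p)$ for all $k\geq0$. The subalgebra $S^k(\mathfrak p)$ lies in loop degrees at least $k$. By the classical PBW theorem, these left ideals have zero intersection. Hence $\bar\xi=0$, and $T_n$ is torsion-free.

Conversely, suppose that $P$ and $T$ are torsion-free. Choose a free resolution $F_\bullet$ of the trivial $P$-module $R$. Its reduction resolves $\mathbb C$ over $U(\mathfrak p)$. The torsion-free complex $T\otimes_PF_\bullet$ has $H_0=V$, and its reduction has
$$H_1=\operatorname{Tor}_1^{U(\mathfrak p)}(U(\mathfrak t),\mathbb C)=0,$$
because $U(\mathfrak t)$ is free over $U(\mathfrak p)$. The long exact sequence shows that $V$ is torsion-free.

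Lifts of a basis of $\bar V_n$ therefore form a basis of every $V_n/\hbar^sV_n$. So the form defined by a homogeneous $r_0\in W_n^0$ lifts to a form $V_n\to R$. The relations are homogeneous, so we may replace the lift by its homogeneous component of the same degree. Proposition 3 then gives $r\in W_n$ with $\bar r=r_0$. ∎

We now pass from the halves to the whole algebras; compare [He] for generic $q$. Put $B^+=P$ in the rational case and $B^+=T$ in the trigonometric case. Let $B^-$ be the same algebra with $\hbar$ replaced by $-\hbar$. Let $H$ be the algebra on the $h_{i,k}$ (and $c$) with their mutual relations. It is a polynomial or Heisenberg algebra, and is (topologically) free. In the trigonometric case, tensor products below are completed.

**Proposition 5.** *Multiplication identifies $B^-\otimes H\otimes B^+$ with $Y_\hbar(\mathfrak g)$, respectively $U_\hbar(\widehat{\mathfrak g})$.*

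*Proof.* If (2) and (3) are omitted, the algebra is $F^-\otimes H\otimes F^+$, with $F^\pm$ free algebras. This is the usual diamond lemma argument: the only overlaps are the Jacobi identities for $(h,e^+,e^-)$, $(h,h,e^\pm)$ and $(h,h,h)$. In the rational case one uses the coefficients of $\hbar^{-1}\log\Psi_j$ as generators of $H$, where $\Psi_j(u)=1+\hbar\sum h_{j,k}u^{-k-1}$.

Let $I^+\subset F^+$ be the ideal of the omitted relations. Commutators with the generators of $H$ multiply symbols by symmetric functions, up to central factors. So $HI^+=I^+H$. By symmetry, it remains to prove $[\xi,e^-_{j,l}]\in I^+H$ whenever $\xi$ is a multiple of a two-letter quadratic relator or of $\sigma$. In both cases $\operatorname{sh}\xi=0$.

In the trigonometric case put $\Psi_j^\pm(u)=\psi_j^\pm(uq^{\mp c/2})$. Taking the commutator with $e^-_{j,l}$ replaces a letter $x$ of colour $j$ by a series $\Psi_j(z_x)$. Moving this series to the right past a letter $x'$ multiplies by $-\omega_{x'x}/\omega_{xx'}$. Thus $\hbar[\xi,e^-_{j,l}]$ is a right $H$-linear combination of the coefficients of the elements $\nabla_x\xi$, expanded at $z_x=\infty$ (or at $z_x=0$ for $\Psi^-$). Here
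$$\nabla_x[f]_\pi=\Big[f\prod_{x'\text{ after }x}\frac{-\omega_{x'x}}{\omega_{xx'}}\Big]_{\pi\setminus x}.$$

By the formula for $\kappa_\pi$, the function $\operatorname{sh}\nabla_x[f]_\pi$ equals $\operatorname{sh}[f]_\pi$ times a factor independent of $f$ and $\pi$. So all these coefficients lie in the kernel of $\operatorname{sh}$. Their weight $n'$ is covered by Lemma 1(a), so their images in $B^+_{n'}$ are torsion.

There are no wheels in weight $n'$. Hence $(\mathrm L_{n'})$ holds, and $B^+_{n'}$ is torsion-free. The coefficients therefore lie in $I^+$, and the factor $\hbar$ can be cancelled in $B^+_{n'}\otimes H$. ∎

The module $B^+$ is a direct summand of $B^-\otimes H\otimes B^+$ before completion. Its torsion is bounded in each weight, so it survives completion. Propositions 4 and 5 therefore give the following.

**Corollary 6.** *The Yangian is free if and only if all the rational statements $(\mathrm L_n)$ hold. The quantum affinization is topologically free if and only if all the trigonometric statements $(\mathrm L_n)$ hold.*

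## 5. Specialization to strings

Let $\lambda=(\lambda^i)$ be a multipartition of $n$. To each part $\beta$, of colour $i$ and length $k_\beta$, attach a variable $y_\beta$ and the *string*
$$y_\beta,\ \tau^{2d_i}y_\beta,\ \dots,\ \tau^{2d_i(k_\beta-1)}y_\beta.$$
Substituting these strings for the variables $z_x$ defines a homomorphism
$$\phi_\lambda:\Lambda_n\to R[y]^{G_\lambda},$$
where $G_\lambda$ permutes parts of equal colour and length.

Fix a total order on multipartitions that refines colourwise dominance. For the least element, all parts are $1$ and $\phi_\lambda$ is injective. Say that $r$ is *supported below $\lambda$* if $\phi_\mu(r)=0$ for all $\mu>\lambda$. Put
$$E_\lambda=\prod_i\ \prod_{\substack{\beta\ne\gamma\\ \text{of colour }i}}\ \prod_{\max(0,k_\beta-k_\gamma)<s\le k_\beta}(y_\gamma-\tau^{2d_is}y_\beta),$$
where the middle product is over ordered pairs. The factors are pairwise nonproportional, and $\deg E_\lambda=\sum_i\langle\lambda^i,\lambda^i\rangle-N$.

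When a factor $\ell$ of $E_\lambda$ vanishes, two strings become *linked*: their union is a string and neither contains the other. Replacing them by their union and their possibly empty intersection does not change the multiset of variables. This gives a multipartition $\mu>\lambda$ with
$$\phi_\lambda(r)|_{\ell=0}=\phi_\mu(r)|_{\ell=0}.\tag{5}$$

**Lemma 7.** *The polynomials supported below $\lambda$ have image exactly $E_\lambda R[y]^{G_\lambda}$ under $\phi_\lambda$. The same statement holds in $\bar\Lambda_n$, with $\bar\phi_\lambda$ and $\bar E_\lambda$.*

*Proof.* Divisibility by $E_\lambda$ follows from (5).

For the converse, consider *layerings*: maps $h$ from the labels to $\{1,2,\dots\}$ that put exactly $(\lambda^i)'_s$ labels of colour $i$ in layer $s$. Let $g$ be a polynomial symmetric in each colour within each layer, and write $g_h$ for its value on the layering $h$. Set
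$$r_g=\sum_hg_h\prod_{\substack{x\ne x',\ |x|=|x'|\\h(x)\le h(x')}}\omega_{xx'}\prod_{\substack{|x|=|x'|\\h(x)<h(x')}}(z_x-z_{x'})^{-1}.$$
Then $\Delta r_g$ is an antisymmetric polynomial, so $r_g\in\Lambda_n$.

A term survives $\phi_\mu$ only if $h$ increases strictly along each string. It then yields a zero-one matrix with row sums $\mu^i$ and column sums $(\lambda^i)'$, so $\lambda^i$ dominates $\mu^i$. Hence $r_g$ is supported below $\lambda$.

For $\mu=\lambda$ this matrix is unique: the part $\beta$ occupies layers $1,\dots,k_\beta$. Reducing $r_g$ modulo $\hbar$ and then specializing gives
$$\bar\phi_\lambda(\bar r_g)=\Big(\prod_\beta k_\beta!\Big)\bar E_\lambda\,\bar g(y),\tag{6}$$
where layer $s$ is filled with the $y_\beta$ such that $k_\beta\ge s$. Differences of power sums of consecutive layers generate $\mathbb C[y]^{G_\lambda}$. So $g\mapsto\phi_\lambda(r_g)/E_\lambda$ is surjective modulo $\hbar$. It does not raise degree. Nakayama's lemma, applied in each bounded degree, shows that it is surjective.

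For each $\lambda$ and each $f$ in a basis of $\mathbb C[y]^{G_\lambda}$, choose $r_{\lambda,f}$ supported below $\lambda$ with $\phi_\lambda(r_{\lambda,f})=E_\lambda f$. These elements span $\Lambda_n$. Their reductions span $\bar\Lambda_n$ and are triangular, with leading specializations $\bar E_\lambda f$. This gives the classical statement. ∎

For adjacent $i,j$, write $a_+=\max(a,0)$ and put
$$o_{ij}(k,l)=\max\big(l(k-p_{ij})_+,\ k(l-p_{ji})_+\big)=kl-\min(kl,\ p_{ij}l,\ p_{ji}k).$$
Let $D^0_\lambda=\prod(y_\gamma-y_\beta)^{o_{ij}(k_\beta,k_\gamma)}$, the product being over parts $\beta,\gamma$ of adjacent colours $i<j$.

**Lemma 8.** *If $r\in W_n^0$, then $D^0_\lambda$ divides $\bar\phi_\lambda(r)$.*

*Proof.* Take variables $z_1,\dots,z_k$ of colour $i$ and one variable $w$ of colour $j$. Expand $r$ in the differences $z_a-w$. It vanishes whenever $p_{ij}+1$ of them vanish, so each monomial involves at least $k-p_{ij}$ of them. Setting all $z_a=y$ gives divisibility by $(y-w)^{(k-p_{ij})_+}$. Apply this to each of $l$ variables $w$ before setting them equal. Then exchange the roles of $i$ and $j$. ∎

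## 6. The lifting theorem

Throughout this section, assume condition 1 of Theorem A.

An *$i$-segment* is a finite arithmetic progression in $\mathbb Z$ with step $2d_i$. Let $i,j$ be adjacent, let $S$ be an $i$-segment, and let $C$ be a $j$-segment. Define:

- $N_1$, the number of points of $C$ that are midpoints of $p_{ij}+1$ consecutive points of $S$;
- $N_2$, the number of points of $S$ that are midpoints of $p_{ji}+1$ consecutive points of $C$.

These count the two kinds of wheels. Put $\nu(S,C)=\max(N_1,N_2)$.

**Lemma 9.**

*(a) If $|S|=k$ and $|C|=l$, then $\sum_{c\in\mathbb Z}\nu(S,c+C)=o_{ij}(k,l)$.*

*(b) If $S,S'$ are linked, then*
$$\nu(S,C)+\nu(S',C)\le\nu(S\cup S',C)+\nu(S\cap S',C).$$
*The same inequality holds in the second argument.*

*Proof.* By symmetry we may assume $p_{ij}=ep$ and $d_j=ed_i$, where $p=p_{ji}$ and $e$ is a positive integer. Translate so that $C\subset2d_j\mathbb Z$. Both counts vanish unless $S\subset-pd_j+2d_i\mathbb Z$, so assume this inclusion. Introduce the integer intervals
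$$(s_1,s_2]=\{a:2d_ja-pd_j\in S\},\qquad(c_1,c_2]=\{a:2d_ja\in C\}.$$
A wheel lies in a segment exactly when its two endpoints do. Hence $N_1=(f_1)_+$ and $N_2=(f_2)_+$, where
$$f_1=\min(c_2,s_2-p)-\max(c_1,s_1),\qquad f_2=\min(c_2,s_2)-\max(c_1+p,s_1).$$
These formulas remain valid for empty intervals. With $\theta(a)=\min(a_+,p)$, we have
$$f_1-f_2=\theta(s_2-c_2)-\theta(s_1-c_1).\tag{7}$$

(a) The length $s_2-s_1$ is $\lfloor k/e\rfloor$ or $\lceil k/e\rceil$, and $\theta$ is nondecreasing. If $k\ge el$, then (7) gives $N_1\ge N_2$ for every relative position of the segments. If $k\le el$, it gives $N_1\le N_2$ for every position. The sums of $N_1$ and $N_2$ over all positions are $l(k-p_{ij})_+$ and $k(l-p_{ji})_+$. This proves (a).

(b) Call a function of an interval $(a,b]$ *supermodular* if
$$f(a,b)+f(a',b')\le f(a,b')+f(a',b)\qquad(a\le a',\ b\le b').$$
Fix one of the two intervals and vary the other. The function $f_2$ satisfies this with equality, since it is a sum of functions of single endpoints. By (7), the monotonicity of $\theta$ and the convexity of $a\mapsto a_+$, the function $(f_1-f_2)_+$ is supermodular. Hence so is $f=\max(f_1,f_2)=f_2+(f_1-f_2)_+$.

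Moreover, $f$ does not decrease when the interval is enlarged. It follows that $\nu=f_+$ is supermodular. Indeed, if both values of $f$ on the left are positive, use the inequality for $f$. Otherwise the left side is at most $f(a,b')_+$.

Finally, the passage from segments to intervals applies a nondecreasing function to the endpoints. This proves (b). ∎

For a part $\beta$ of colour $i$, let $S_\beta=\{0,2d_i,\dots,2d_i(k_\beta-1)\}$. Define
$$D_\lambda=\prod_{\beta,\gamma}\ \prod_{c\in\mathbb Z}(y_\gamma-\tau^cy_\beta)^{\nu(S_\beta,\,c+S_\gamma)},$$
with $\beta,\gamma$ running over parts of adjacent colours $i<j$. This polynomial is $G_\lambda$-invariant. Lemma 9(a) says that $\bar D_\lambda=D_\lambda^0$. Lemma 9(b) says that, in the situation of (5),
$$D_\lambda|_{\ell=0}\quad\text{divides}\quad D_\mu|_{\ell=0}.\tag{8}$$

**Lemma 10.** *Let $r\in\Lambda_n$, and suppose $D_\mu$ divides $\phi_\mu(r)$ for all $\mu>\lambda$. Then there is $r'$ supported below $\lambda$ such that $D_\lambda$ divides $\phi_\lambda(r-r')$.*

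*Proof.* Write $f=\phi_\lambda(r)$, $D=D_\lambda$ and $E=E_\lambda$. By (5) and (8), $f\in(\ell,D)$ for every linear factor $\ell$ of $E$.

First work in $K[y]$. Let $\ell'$ be another factor of $E$. Its restriction to $\ell=0$ is nonzero and involves at most one colour. Every factor of $D|_{\ell=0}$ involves two colours. So $\ell'$ is a nonzerodivisor modulo $(\ell,D)$. Induction on the number of factors gives $\bigcap_\ell(\ell,D)=(E,D)$. Therefore $\hbar^sf\in(E,D)R[y]$ for some $s$.

Next, $\hbar$ is a nonzerodivisor modulo $(E,D)$. To see this, suppose $\hbar u=aE+bD$. Since $\bar E$ and $\bar D$ are coprime, $(\bar a,\bar b)=\bar c\,(\bar D,-\bar E)$ for some $c\in R[y]$. Subtract $c(D,-E)$ from $(a,b)$ and divide by $\hbar$ to get $u\in(E,D)$.

Thus $f=aE+bD$ in $R[y]$. By averaging, we may take $a$ to be $G_\lambda$-invariant. Lemma 7 supplies $r'$ supported below $\lambda$ with $\phi_\lambda(r')=aE$. ∎

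**Proposition 11.** *Statement $(\mathrm L_n)$ holds for all $n$. The elements of $W_n^0$ supported below $\lambda$ have image exactly $\bar E_\lambda D^0_\lambda\,\mathbb C[y]^{G_\lambda}$ under $\bar\phi_\lambda$.*

*Proof.* Let $f\in\mathbb C[y]^{G_\lambda}$. By Lemma 7, there is $r$ supported below $\lambda$ with $\phi_\lambda(r)=E_\lambda D_\lambda f$. Apply Lemma 10 at the smaller multipartitions, in decreasing order. Each correction leaves all larger specializations unchanged. So we may assume that $D_\mu$ divides $\phi_\mu(r)$ for every $\mu$.

Take $\mu$ with one part of colour $i$ and length $p_{ij}+1$, and all other parts of length one. Divisibility by $D_\mu$ shows that $r$ vanishes on the corresponding wheels. Hence $r\in W_n$.

Conversely, let $r_0\in W_n^0$ be supported below $\lambda$. By Lemmas 7 and 8, and because $\bar E_\lambda$ and $D^0_\lambda$ are coprime, $\bar\phi_\lambda(r_0)=\bar E_\lambda D^0_\lambda f$ for an invariant $f$. Subtract the reduction of the element $r$ just constructed, and continue with the next smaller multipartition. After finitely many steps the remainder is zero, so $r_0$ lifts to $W_n$. ∎

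By Corollary 6, condition 1 of Theorem A implies the other three.

## 7. The obstruction

Suppose condition 1 fails. Choose adjacent $i,j$ such that $p=p_{ij}>p'=p_{ji}$ and $p'\nmid p$. Take
$$n=(p+1)\alpha_i+(p'+1)\alpha_j,$$
with variables $z_0,\dots,z_p$ of colour $i$ and $w_0,\dots,w_{p'}$ of colour $j$. Let $\hat z$ and $\hat w$ be their respective means, and put
$$r_0=\prod_{a=0}^p(z_a-\hat w)+(\hat z-\hat w)^{p-p'}\prod_{b=0}^{p'}(\hat z-w_b)-(\hat z-\hat w)^{p+1}.$$
If all $z_a$ coincide, the first and third terms cancel. If all $w_b$ coincide, the second and third terms cancel. In each case the remaining term vanishes on the classical wheel. So $r_0\in W_n^0$. Setting all $z_a=y$ and all $w_b=y'$ gives $(y-y')^{p+1}$.

Suppose $r\in W_n$ lifts $r_0$. Substitute
$$z_a=\tau^{d_i(2a-p)}y,\qquad w_b=\tau^{d_j(2b-p')}y'.$$
The result vanishes when $y=w_b$ for some $b$, and when $y'=z_a$ for some $a$. It is therefore divisible by $y-\tau^cy'$ for every $c$ in
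$$\{d_i(2a-p):0\le a\le p\}\ \cup\ \{d_j(2b-p'):0\le b\le p'\}.$$
Since $d_ip=d_jp'$, these two sets subdivide the same interval into $p$ and $p'$ equal parts. Their union has
$$p+p'+1-\gcd(p,p')\ge p+2$$
elements. Reducing modulo $\hbar$, we find that $(y-y')^{p+2}$ divides $(y-y')^{p+1}$, which is impossible.

So $(\mathrm L_n)$ fails in both cases. By Corollary 6, this completes the proof of Theorem A. ∎

## 8. Multiplicities and vertex operators

We use the following standard facts from [K, Chapters 2 and 4]. A Lie conformal algebra $L$ has a Lie algebra $\operatorname{Lie}L$ of formal modes $a_{(k)}$, $k\in\mathbb Z$. As a vector space it is subject only to linearity in $a$ and to $(\partial a)_{(k)}=-ka_{(k-1)}$. The nonnegative modes span a subalgebra $\operatorname{Lie}_+L$, and $a\mapsto a_{(-1)}$ identifies $L$ with $\operatorname{Lie}L/\operatorname{Lie}_+L$. For $j\ge0$,
$$(a_{(j)}b)_{(k)}=\sum_s(-1)^s\binom js[a_{(j-s)},b_{(k+s)}].\tag{9}$$

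### Proof of Theorem B

The series $e_i(z)\in\mathfrak t[[z^{\pm1}]]$ are mutually local. By Dong's lemma they generate a Lie conformal algebra $L$, and each $L_n$ is finitely generated over $\mathbb C[\partial]$.

The relations of $\mathfrak t$ amount to the vanishing of certain iterated products in $L$, so they hold in $\operatorname{Lie}L$. The natural surjection $\operatorname{Lie}L\to\mathfrak t$ therefore has an inverse. By (9) and Proposition 4, it identifies $\operatorname{Lie}_+L$ with $\mathfrak p$.

Give $a\in L$ degree $\delta$ if $a_{(k)}$ has loop degree $\delta+k$. Decompose $L_n$ into graded cyclic $\mathbb C[\partial]$-modules. A free summand contributes one dimension to every $\mathfrak t_{n,k}$. A nonfree summand contributes a nonzero finite-dimensional space in total. The automorphism $e_{i,k}\mapsto e_{i,k+1}$ shows that $\dim\mathfrak t_{n,k}$ is periodic in $k$. Hence $L_n$ is free.

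Let $M_n(t)$ be the sum of $t^\delta$ over a homogeneous basis of $L_n$. Iterated products of the $e_i$ have $\delta\ge0$, so $M_n\in\mathbb N[t]$. The first two formulas of the theorem follow.

By the classical PBW theorem, $\bar V$ has the same character as $\operatorname{Sym}(\mathfrak t/\mathfrak p)$. This is the left side of (1), expanded in $t^{-1}$.

By Proposition 3, the graded dual of $\bar V_n$ is $W_n^0$. A homogeneous $r$ pairs with loop degree
$$-N+\sum_{i<j\text{ adjacent}}n_in_j-\deg r.$$
If $r$ has leading specialization $\bar E_\lambda D^0_\lambda f$, this number equals
$$c(\lambda)-\sum_i\langle\lambda^i,\lambda^i\rangle-\deg f.$$
The Hilbert series of $\mathbb C[y]^{G_\lambda}$ is $\prod_i(t)_{\lambda^i}^{-1}$. Proposition 11 now gives the right side of (1). ∎

### Proof of Theorem C

Hua's formula [Hu, Theorem 4.9] states that (1) holds when $M_n$ is replaced by $A_n$ and $c(\lambda)$ is replaced by
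$$c'(\lambda)=\sum_{i<j}p_{ij}\langle\lambda^i,\lambda^j\rangle.$$

Recall that $V_Q=\mathbb C[\alpha_i(-k):i\in I,\ k>0]\otimes\mathbb C_\varepsilon[Q]$. The form on $Q=\mathbb Z^I$ is allowed to be degenerate. The element $\alpha_i(-k)$ has conformal weight $k$, and $e^n$ has conformal weight $(n,n)/2$.

On the component of weight $n\ne0$, the operator $\partial$ is multiplication by $\sum n_i\alpha_i(-1)$ plus a derivation preserving polynomial degree. It is therefore injective. Since $\mathcal L_n$ is finitely generated, it is free. An element of conformal weight $w$ has degree $\delta=1-w$.

Put
$$\mathcal V=U(\operatorname{Lie}\mathcal L)\otimes_{U(\operatorname{Lie}_+\mathcal L)}\mathbb C.$$
As in the previous proof, it suffices to show that the character of $\mathcal V$ is Hua's sum.

The diagonal action on the vacuum vector gives maps $\mathcal V\to V_Q^{\otimes s}$, and these are jointly injective. Indeed, take an element of PBW degree $s$, and project its image to the summands having nonzero $Q$-degree in every tensor factor. The result is the symmetrization of its symbol in $\operatorname{Sym}^s\mathcal L$, which is nonzero. So matrix coefficients of these tensor powers span the graded dual of $\mathcal V$.

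In one tensor factor, the Frenkel–Kac product formula is
$$\prod_xY(e^{\alpha_{|x|}},z_x)\,\mathbf 1=\pm\prod_{x\text{ before }x'}(z_x-z_{x'})^{a_{|x||x'|}}\exp\Big(\sum_x\sum_{k>0}\frac{\alpha_{|x|}(-k)}kz_x^k\Big)e^{\sum_x\alpha_{|x|}}.$$
The coefficients of the exponential span all polynomials symmetric in each colour. By locality, the rational function underlying a matrix coefficient is independent of the ordering, and it determines the corresponding form on $\mathcal V$.

Use the reference ordering, and multiply this rational function by $\prod_{|x|<|x'|}(z_x-z_{x'})^{p_{|x||x'|}}$. The graded dual of $\mathcal V_n$ is thereby identified with the span of the polynomials
$$\sum_hg_h\prod_{\substack{x\ne x',\ |x|=|x'|\\h(x)=h(x')}}(z_x-z_{x'})\prod_{\substack{|x|<|x'|\\h(x)\ne h(x')}}(z_x-z_{x'})^{p_{|x||x'|}}.\tag{10}$$
Here $h$ assigns labels to tensor factors, which we again call layers. The number of labels of each colour in each layer is fixed arbitrarily, and $g$ is symmetric in each colour within each layer.

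A term of (10) survives $\bar\phi_\mu$ only if each part of $\mu$ meets each layer at most once. Two parts of lengths $k,l$ then share at most $\min(k,l)$ layers. So every $\bar\phi_\mu$-specialization is divisible by
$$D'_\mu=\prod_{\beta,\gamma}(y_\beta-y_\gamma)^{p_{ij}(k_\beta k_\gamma-\min(k_\beta,k_\gamma))},$$
where $\beta,\gamma$ run over parts of colours $i<j$. By Lemma 7, a leading specialization is also divisible by $\bar E_\mu$.

Conversely, take the layer sizes to be $(\lambda^i)'_s$. The argument leading to (6) shows that (10) is supported below $\lambda$. It also shows that its specialization is a nonzero constant times $\bar E_\lambda D'_\lambda\,g(y)$, and that $g(y)$ can be any invariant.

The graded dual of $\mathcal V_n$ therefore has a filtration with quotients $\bar E_\lambda D'_\lambda\,\mathbb C[y]^{G_\lambda}$. A homogeneous $r$ pairs with loop degree $-N+\sum_{i<j}p_{ij}n_in_j-\deg r$. Summing over $\lambda$ gives Hua's sum, which proves the formula for $A_n$.

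Finally, suppose all $p_{ij}\le1$. Then $c=c'$, so $M_n=A_n$. The iterated products that express the relations of $\mathfrak t$ vanish in $V_Q$, because their conformal weights are less than $(n,n)/2$. We obtain a surjection $\mathfrak t\to\operatorname{Lie}\mathcal L$. Both sides have dimension $A_n(1)$ in each bidegree $(n,k)$, so it is an isomorphism. ∎
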